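\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}\newcommand{\PP}{\mathbb P}\newcommand{\TT}{\mathbb T}
\newcommand{\Ad}{\mathbb A}\newcommand{\OO}{\mathcal O}\newcommand{\EE}{\mathcal E}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\fn}{\mathfrak n}\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\fo}{\mathfrak o}
\newcommand{\GL}{\mathrm{GL}_2}\newcommand{\SL}{\mathrm{SL}_2}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\val}{val}
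\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{The rank generated by higher Heegner points\\ on elliptic curves over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $E$ be a modular elliptic curve over a global function field of any characteristic, and let $\fp$ be any finite prime. We show that the Heegner points of $\fp$-power conductor have non-zero $\chi$-component for all but a proportion $O(1/n)$ of the anticyclotomic characters $\chi$ of conductor $\fp^n$, and that the Mordell--Weil rank along the tower is asymptotic to the degree. The reduction of $E$ at $\fp$ may be supersingular or additive. If it is good and ordinary, the proportion decays faster than any power of $n$. We also show that, unlike over $\QQ$, there can be exponentially many exceptional characters.
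\end{abstract}

\section{Introduction}

B.~Mazur \cite{Mazur} conjectured that Heegner points remain non-trivial in the anticyclotomic $\ZZ_p$-extension of an imaginary quadratic field, and this was proved by C.~Cornut and V.~Vatsal \cite{Cornut,Vatsal,CV}. F.~Breuer \cite{Br04} obtained an analogue over $\FF_q(T)$ for odd $q$: the traces of Heegner points to a $\ZZ_p^\infty$-tower generate a group of infinite rank. He later extended this to all global function fields of odd characteristic \cite{Br07}. Infinite rank over certain subfields of the tower was shown by Breuer and B.-H.~Im \cite{BI} and, in analytic rank one, by S.~Choi, Im and B.~Kim \cite{CIK}. If the component of a Heegner point at a character $\chi$ is non-zero, then the work of S.~Vigni \cite{Vigni} and C.~Qiu \cite{Qiu} determines the corresponding algebraic and analytic ranks.

Over $\QQ$, the characters of $\ZZ_p$ of a given order are all conjugate, so one non-zero component at each level gives all of them. Over a function field there are exponentially many characters of conductor $\fp^n$, and each has only $O(n)$ conjugates. Infinite rank therefore says little about a typical character. Here we prove that almost all components are non-zero, and that ``almost all'' cannot be replaced by ``all but finitely many''.

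Let $k$ be a global function field with constant field $\FF_q$, of any characteristic $p$. Fix a place $\infty$, and let $A\subset k$ be the ring of functions with no pole away from $\infty$. Let $E/k$ be an elliptic curve of conductor $\fn\infty$ with split multiplicative reduction at $\infty$. Fix a Drinfeld modular parametrization $\pi:X_0(\fn)\to E$ over $k$. Since cuspidal divisor classes are torsion, we may take $\pi$ to send all cusps to $0$.

Let $\fp$ be any prime of $A$, and write $\fn=\fp^e\fn'$ with $\fp\nmid\fn'$. Let $K/k$ be a separable quadratic extension in which $\infty$ does not split and all primes dividing $\fn'$ split. Choose $\mathfrak N\subset\OO_K$ with $\OO_K/\mathfrak N\cong A/\fn'$, and put $\OO_n=A+\fp^n\OO_K$. For $n\ge e$ the lattices $\OO_n\subset(\mathfrak N\cap\OO_{n-e})^{-1}$ define a point $x_n\in X_0(\fn)$. We set
\[
P_n=\pi(x_n),\qquad G_n=\Pic(\OO_n)/\Pic(A),\qquad h_n=|G_n|,\qquad G=\varprojlim G_n .
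\]
The point $P_n$ is defined over the subfield $K_n$ of the ring class field $K[\fp^n]$ with $\Gal(K_n/K)=G_n$. If $A=\FF_q[T]$, then $K_n=K[\fp^n]$.

A character $\chi$ of $G$ has conductor $\fp^n$ if $n$ is least such that $\chi$ factors through $G_n$. We then put
\[
P_\chi=\sum_{\sigma\in G_n}\chi(\sigma)P_n^\sigma\in E(K_n)\otimes\CC,
\qquad r(\chi)=\operatorname{ord}_{s=1}L(E/K,\chi,s).
\]
Call $\chi$ \emph{exceptional} if $P_\chi=0$ (or if $n<e$), and let $\EE(n)$ be the number of exceptional characters of $G_n$. Implied constants below do not depend on $n$ or $\chi$.

\begin{theorem}\label{T1}
For every prime $\fp$ we have $\EE(n)=O(h_n/n)$. Consequently $r(\chi)=1$ for all but $O(h_n/n)$ characters of $G_n$, and for every $\varepsilon>0$
\[
\rank E(K_n)=h_n+O(h_n\,n^{-1+\varepsilon}).
\]
\end{theorem}

Since $E$ is non-isotrivial, the next result applies to all but finitely many $\fp$.

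\begin{theorem}\label{T2}
If $E$ has good ordinary reduction at $\fp$, then for every $B>0$
\[
\EE(n)=O(h_n\,n^{-B}),\qquad \rank E(K_n)=h_n+O(h_n\,n^{-B}).
\]
\end{theorem}

The full analogue of Mazur's conjecture would say that $\EE(n)$ is bounded. This is false, already in the setting of \cite{Br04}. Let $G_0$ be the torsion subgroup of $G$.

\begin{theorem}\label{T3}
Let $q$ be odd, $A=\FF_q[T]$ and $\fp=(T)$. There exist $E$ and $K$ as above, with $\fp\nmid\fn$, for which $\gg h_n^{1/4}$ characters of $G_n$ are trivial on $G_0$, are exceptional, and have $r(\chi)\ge3$.
\end{theorem}

\noindent{\bf Remark.} Let $y_n$ be the $G_0$-trace of $P_n$. For large $n$ there are $\gg h_n$ characters of conductor $\fp^n$ trivial on $G_0$, so Theorem \ref{T1} gives $y_n\notin E(K_{n-1})\otimes\QQ$. Hence the $y_n$ are linearly independent from some point on. This contains the infinite rank theorems of \cite{Br04,Br07}, and extends them to $p=2$ and to $\fp\mid\fn$. We do not know whether Theorem \ref{T2} holds at the remaining primes, or whether $\EE(n)=O(h_n^{1-\delta})$ for some $\delta>0$.

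\medskip
At an ordinary prime the Heegner points define a bounded $p$-adic measure on $G$, and Iwasawa theory over function fields usually assumes ordinarity (see e.g.\ \cite{TTT}). The main point in Theorem \ref{T1} is that, whatever the reduction at $\fp$, additive twists of the newform become ordinary modulo $p$. We treat $G_0$ by separating its geometric elements from the others, as in \cite{Cornut,Vatsal,Br04}. Like Vatsal we then use unipotent flows, but the cusps allow us to get by with M.~Ratner's shearing argument \cite{Ratner}. Theorem \ref{T2} rests on a counting version, in infinitely many variables, of P.~Monsky's theorem on zeros of $p$-adic power series \cite{Monsky}.

We describe $G$ in \S\ref{Stower}, and express the Heegner points through automorphic forms in \S\ref{Smod}. The ordinary forms are constructed in \S\ref{Sord}. The dynamical and analytic ingredients are in \S\ref{Sdyn} and \S\ref{SL}. The last three sections prove the theorems.

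\section{The class field tower}\label{Stower}

Let $\Ad$ and $\Ad_f$ be the ad\`eles and finite ad\`eles of $k$. Let $\varpi$ be a uniformizer of the completion $A_\fp\subset k_\fp$; we also write $\fp^m$ for $\varpi^mA_\fp$. Let $\TT$ be the torus $K^\times/k^\times$, and let $\mathcal U\subset\TT(\Ad_f)$ be the image of the local units away from $\fp$. As $\TT(k_\infty)$ is compact, $\TT(k)$ is discrete and cocompact in $\TT(\Ad_f)$, and
\[
G=\TT(k)\backslash\TT(\Ad_f)/\mathcal U .
\]
Write $\OO_K\otimes A_\fp=A_\fp\omega+A_\fp$, with $\omega^2=a_1\omega-a_0$. For $m\ge1$ the classes of $1+x\omega$, $x\in\fp^m$, form a pro-$p$ subgroup $\TT_m\subset\TT(k_\fp)$, and $G_m$ is the quotient of $G$ by its image. For large $m$ it embeds in $G$, by discreteness. Thus $h_n\asymp|\fp|^n$.

Call a continuous homomorphism $\psi:G\to\ZZ_p$ \emph{slow} if there is a constant $C$ such that $\psi(\TT_n)\subset p^s\ZZ_p$ whenever $n\ge Cp^s$.

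\begin{proposition}\label{tower}
The exponent of $G_n$ is $O(n)$. The group $G_0$ is finite, and $G\cong G_0\times\Gamma$, where $\Gamma=\ZZ_p^\infty$ is a countable product whose coordinate functions are slow.
\end{proposition}

\begin{proof}
We have $(1+x\omega)^p=1+x^p\omega^p$, and $\omega^p\notin k_\fp$ by separability. So $\TT_m$ is torsion-free and $\TT_m^p\subset\TT_{pm}$. This bounds the exponent. It also shows that $G_0$ is finite and that $\Gamma=G/G_0$ is a torsion-free pro-$p$ group which is not finitely generated.

A principal unit of a local field $\FF'((y))$ is uniquely a product $\prod(1+by^i)^{c_{b,i}}$ with $c_{b,i}\in\ZZ_p$, where $p\nmid i$ and $b$ runs through an $\FF_p$-basis of $\FF'$. If the unit is $\equiv1\bmod y^n$, then $p^s\mid c_{b,i}$ for $n\ge ip^s$. Map $G$ into some $\TT_m$ by a power map, and then into the principal units of $K\otimes k_\fp$ by $t\mapsto t/\bar t$. The $c_{b,i}$ give countably many slow homomorphisms, which separate the points of $\Gamma$.

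The slow homomorphisms form a saturated $\ZZ_p$-submodule of $\mathrm{Hom}(\Gamma,\ZZ_p)$. Saturating the spans of the first few of ours, one after another, we obtain a separating sequence $\psi_1,\psi_2,\ldots$ of slow homomorphisms which is linearly independent modulo $p$. It defines an isomorphism $\Gamma\to\ZZ_p^\infty$. This group is projective, so $G\to\Gamma$ splits.
\end{proof}

Linear changes of finitely many coordinates preserve slowness.

\begin{lemma}\label{line}
Let $\FF$ be a finite field of characteristic $p$ and let $0\ne f\in\FF[[\Gamma]]$. After a linear change of finitely many coordinates, the image of $f$ in $\FF[[\ZZ_p]]$ under the first coordinate is non-zero.
\end{lemma}

\begin{proof}
The image of $f$ in some $\FF[[\ZZ_p^a]]$ is non-zero. If $a\ge2$, this factorial ring has infinitely many non-associate primes $\gamma-1$, with $\gamma\in\ZZ_p^a$ primitive. Divide by one which does not divide $f$, and repeat.
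\end{proof}

For each prime $v\ne\fp$ of $A$ which ramifies in $K$, let $\sigma_v\in\TT(k_v)$ be the class of a uniformizer of $K_v$. Let $G_1\subset G_0$ be the group they generate.

\begin{lemma}\label{geom}
The group $G_1$ is the direct product of the groups $\langle\sigma_v\rangle$, each of order $2$. If $\sigma\in G_0$ has a representative in $\TT(\Ad_f)$ whose $\fp$-component lies in $\TT(k)$, then $\sigma\in G_1$.
\end{lemma}

\begin{proof}
The elements of $\TT(\Ad_f)/\mathcal U$ with trivial $\fp$-component embed in $G$, because $\TT(k)$ embeds in $\TT(k_\fp)$. They form a direct sum of copies of $\ZZ$, one for each split prime, and of the groups $\langle\sigma_v\rangle$. The element $\sigma$ lies in the torsion of this sum.
\end{proof}

\section{Modular parametrizations}\label{Smod}

By a \emph{form} with values in a ring we mean a function $w$ on $\GL(k)\backslash\GL(\Ad)/\Ad^\times$ such that
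\begin{itemize}
\item each $w(g)$ is a finitely additive measure of total mass $0$ on the compact open subsets of $\PP^1(k_\infty)$, with values in that ring;
\item $w(gh)(B)=w(g)(hB)$ for $h\in\GL(k_\infty)$;
\item $w$ is right invariant under an open subgroup of $\GL(\Ad_f)$.
\end{itemize}
These are the harmonic cochains of \cite{GR}, in ad\`elic notation. The group $\GL(\Ad_f)$ acts on forms by right translation.

\begin{lemma}\label{finite}
There are only finitely many forms with values in a given finite field which are fixed by a given compact open subgroup of $\GL(\Ad_f)$.
\end{lemma}

\begin{proof}
Such a form is a finite collection of harmonic cochains on the tree at $\infty$, each invariant under a congruence subgroup. The quotient of the tree is a finite graph with finitely many half-lines attached. On each half-line, harmonicity determines all values from the first one.
\end{proof}

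Write $[z,g]$ for the point of $X_0(\fn)$ given by $z$ in the Drinfeld half-plane $\Omega$ and $g\in\GL(\Ad_f)$. Let $E=\mathbb G_m/q_E^\ZZ$ be the Tate uniformization. Both uniformizations are defined over $k_\infty$. We use the following facts from \cite{Drinfeld,GR,Longhi}. The map $z\mapsto\pi[z,g]$ lifts to an invertible function $\Theta_g$ on $\Omega$, and there is a $\ZZ$-valued form $\varphi$ such that $\Theta_g(z)/\Theta_g(z')$ is the multiplicative integral of $s\mapsto(z-s)/(z'-s)$ against $\varphi(g)$. The functions $g\mapsto\varphi(g)(B)$ lie in the cuspidal representation attached to $E$, and $\varphi$ is a newvector for the finite part of that representation.

Identify $K$ with $k^2$, so that $K^\times\subset\GL(k)$ has two conjugate fixed points $z_0,\bar z_0\in\Omega$. In $\GL(k_\fp)$ put
\[
d=\diag(\varpi,1),\qquad u(x)=\mat{1}{x}{0}{1}.
\]
Choose $g_0\in\GL(\Ad_f)$ with $x_n=[z_0,g_0d^n]$, whose $\fp$-component sends the standard basis to $(\omega,1)$. By complex multiplication, with a suitable normalization of the Artin map, $x_n^t=[z_0,tg_0d^n]$ for $t\in\TT(\Ad_f)$. The matrix $\tau(x)=g_0^{-1}(1+x\omega)g_0$ satisfies
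\begin{equation}\label{tau}
d^{-m}\tau(x)d^m=\begin{pmatrix}1+a_1x&x\varpi^{-m}\\-a_0x\varpi^m&1\end{pmatrix}.
\end{equation}

Let $\hat K$ be the completion of $K$ at $\infty$. It contains every $K_n$, as $\infty$ splits completely in $K_n/K$. Its group $\hat K^1\cong\TT(k_\infty)$ of elements of norm $1$ has an infinite torsion-free open pro-$p$ subgroup, so there is a continuous surjection $\kappa:\hat K^1\to\ZZ_p$. In the spirit of \cite{BD,Longhi}, define
\[
\ell:E(\hat K)=\hat K^\times/q_E^\ZZ\to\ZZ_p,\quad x\mapsto\kappa(x/\bar x),
\qquad\quad \beta(s)=\kappa\Big(\frac{z_0-s}{\bar z_0-s}\Big).
\]
The function $\beta:\PP^1(k_\infty)\to\ZZ_p$ is surjective by Hilbert's Theorem 90, and $\TT(k_\infty)$ changes it only by additive constants.

Fix a finite extension $\mathcal K/\QQ_p$ containing the roots of unity of order $p|G_0|$, with ring of integers $\fo$ and residue field $\FF$. We identify complex and $\bar\QQ_p$-valued characters of finite order. For a form $w$ with values in $\FF$, or with bounded values in $\mathcal K$, put
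\[
F_w(g)=\int\beta\,dw(g).
\]
This function is left $\GL(k)$-invariant and right $\TT(k_\infty)$-invariant. For $g=tg_0d^n$, the conjugate of $\Theta_g(z_0)$ agrees with $\Theta_g(\bar z_0)$ modulo $q_E^\ZZ$. The two have the same absolute value, so they are equal. Hence
\begin{equation}\label{ell}
\ell(P_n^t)=F_\varphi(tg_0d^n).
\end{equation}

\begin{lemma}\label{nonconst}
Let $w$ be an $\FF$-valued form. If $F_w$ is constant on $tg_0\SL(k_\fp)$ for each $t\in\TT(\Ad_f)$, then $w=0$.
\end{lemma}

\begin{proof}
Let $\mathrm{St}$ be the space of locally constant $\FF$-valued functions on $\PP^1(k_\infty)$ modulo constants. It is irreducible under $\SL(k_\infty)$. Indeed, a non-zero element is represented by a function supported in a ball $B\subset k_\infty$ about $0$. As $B$ is a pro-$p$ group, the span of the $B$-translates contains a non-zero invariant function, hence $1_B$. The translates of $1_B$ and their dilates by squares span $\mathrm{St}$.

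The function $F_w$ is right invariant under an open subgroup of $\GL(\Ad)$. By strong approximation it is constant on $tg_0\SL(\Ad)$. For $g$ in this coset, $w(g)$ therefore kills $\beta\circ h-\beta$ for all $h\in\SL(k_\infty)$. These functions span $\mathrm{St}$, since $\beta$ is not constant modulo $p$. So $w(g)=0$. Thus $w(g)=0$ whenever $\det g\in k^\times k_\infty^\times N_{K/k}(\Ad_K^\times)\det g_0$. This set is all of $\Ad^\times$, because $\infty$ does not split in $K$.
\end{proof}

\section{Ordinary forms modulo $p$}\label{Sord}

Let $V$ be the $\mathcal K$-span of the translates of $\varphi$. It carries the $\GL(\Ad_f)$-invariant $p$-adic norm $\|w\|=\sup_{g,B}|w(g)(B)|$. Fix a character $\chi_0$ of $G_0$, extended trivially to $\Gamma$, and put
\[
w=\prod_v\big(1+\chi_0(\sigma_v)\,g_0^{-1}\sigma_vg_0\big)\varphi\ \in V .
\]
At each $v$ in this product, $\varphi$ is spherical and $g_0^{-1}\sigma_vg_0$ moves its vertex in the tree to a neighbour. The stabilizers of two adjacent vertices generate a group containing $\SL(k_v)$, so the two spherical vectors are not proportional. Hence $w\neq0$, and $w$ is still a newvector at $\fp$.

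Let $\theta:\Ad/k\to\mu_p$ be a character whose $\fp$-component has conductor $A_\fp$. For $j\ge1$ and $c\in A_\fp^\times$ define
\[
w_{c,j}=\sum_{x\in\fp^{-j}/A_\fp}\theta(-cx)\,u(x)w,\qquad w_j=w_{1,j}.
\]
Then $w_{c,j}=\diag(c^{-1},1)w_j$ depends only on $c\bmod\fp^j$, and
\begin{equation}\label{step}
w_{j+1}=\sum_{x\in\fp^{-j-1}/\fp^{-j}}\theta(-x)\,u(x)w_j .
\end{equation}

\begin{proposition}\label{norm}
The sequence $\|w_j\|$ is eventually constant and non-zero.
\end{proposition}

\begin{proof}
It is non-increasing by (\ref{step}), and the valuation is discrete. So it suffices to bound it away from $0$.

Let $\OO_\infty\subset k_\infty$ be the valuation ring, with uniformizer $\varpi_\infty$ and residue field of order $q_\infty$. The cusp form $f(g)=w(g)(\OO_\infty)$ has a Fourier expansion with respect to $\theta$,
\[
f(\diag(y,1))=\sum_{\xi\in k^\times}W(\xi y)\qquad(y\in\Ad^\times).
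\]
Here $W$ is supported in a compact open product $D=\prod D_v\subset\Ad$ of fractional ideals, where $D_\fp=A_\fp$ and $D_\infty$ is the annihilator of $\OO_\infty$ under $\theta$. Splitting $\OO_\infty$ into its residue classes gives
\[
W(y)=q_\infty W(y\varpi_\infty)\qquad(y\in D).
\]
Since $w$ is a newvector at $\fp$, there is an id\`ele $y_0$ with $\fp$-component $1$ and $W(y_0)\neq0$. Replacing $w$ by $w_j$ multiplies $W(y)$ by $|\fp|^j$ if $y_\fp\in1+\fp^j$, and by $0$ otherwise.

Let $|D|$ be the largest norm of an id\`ele in $D$. For large $j$, let $m\ge0$ be maximal with $|\fp|^jq_\infty^{-m}>|D|/|y_0|$, and put $y=y_0\varpi_\infty^m$. Suppose that some $\xi\ne1$ contributes to the expansion of $w_j$ at $y$. Then $(\xi-1)y$ lies in $D$ and has $\fp$-component in $\fp^j$. The product formula gives $|y|\le|D||\fp|^{-j}$, contrary to the choice of $m$. Hence
\[
w_j(\diag(y,1))(\OO_\infty)=|\fp|^jq_\infty^{-m}\,W(y_0).
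\]
By maximality of $m$, the factor $|\fp|^jq_\infty^{-m}$ is a power of $p$ with bounded exponent.
\end{proof}

Rescale $w$ so that $\|w_j\|=1$ for large $j$, and denote reduction to $\FF$ by a bar. For large $j$ the form $v_j=d^j\bar w_j$ is non-zero. It is fixed by $u(A_\fp)$, because $\bar\theta=1$. By (\ref{step}),
\[
v_{j+1}=Uv_j,\qquad\text{where } U=\sum_{x\in A_\fp/\fp}u(x)d .
\]
For $l$ large, the first of these forms is fixed by
\[
I=\{h\in\GL(A_\fp)\mid h\equiv\mat{1}{*}{0}{1}\bmod\fp^l\}.
\]
On $I$-invariant forms, $U$ is the Hecke operator $IdI$. So all the $v_j$ have a common level, and by Lemma \ref{finite} the sequence is eventually periodic.

From now on fix $j$ and $b\ge1$ with $U^bv_j=v_j\neq0$. The matrices $\diag(c^{-1},1)$ normalize $I$ and commute with $U$. Therefore
\[
\mathcal V=\{U^id^j\bar w_{c,j}\mid i\ge0,\ c\in A_\fp^\times\}
\]
is a finite set of non-zero $I$-invariant forms, on which $U^b$ is the identity.

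Let $m$ be large and $x\in\fp^m$. By (\ref{tau}), the matrix $d^{-m}\tau(x)d^m$ lies in $I$. As $x$ runs through $\fp^m/\fp^{m+1}$, these matrices times $d$ represent $IdI/I$. So for $v\in\mathcal V$ the function $t\mapsto F_v(tg_0d^m)$ on $G$ is $\TT_m$-invariant, and
\[
\sum_{t'\in\TT_m/\TT_{m+1}}F_v(tt'g_0d^{m+1})=F_{Uv}(tg_0d^m).
\]
Moreover $\bar\chi_0(t)F_v(tg_0d^m)$ is $G_1$-invariant, by the definition of $w$. Hence the formula
\begin{equation}\label{measure}
\mu_v(tG_0\TT_m)=\sum_{\sigma\in G_0/G_1}\bar\chi_0(\sigma t)\,F_{U^{-m}v}(\sigma tg_0d^m)
\end{equation}
defines an $\FF$-valued measure on $\Gamma=G/G_0$, that is, an element $\mu_v\in\FF[[\Gamma]]$.

\section{Independence of horocycles}\label{Sdyn}

The aim of this section is the following result.

\begin{proposition}\label{nonzero}
We have $\mu_v\ne0$ for every $v\in\mathcal V$.
\end{proposition}

Put $S=\SL(k_\fp)$ and $S^+=u(k_\fp)$, and let $a=\diag(\vartheta,\vartheta^{-1})$ with $\vartheta=\varpi^b$. We consider spaces $X=g^{-1}\Delta g\backslash S$, where $g\in\GL(k_\fp)$ and $\Delta$ is the intersection of $\SL(k)$ with a compact open subgroup of the ad\`elic group away from $\fp$. The \emph{cusps} of $X$ are the points of $g^{-1}\PP^1(k)$. The class of $h\in S$ has compact $S^+$-orbit if $h\infty$ is a cusp, where $\infty$ here denotes the point $(1:0)$. Otherwise we call this class \emph{non-cuspidal}.

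The action of $S$ is mixing for the Haar probability measure $m_X$ \cite{HM}. Let $f$ be a real locally constant function of compact support on $X$. Then
\begin{equation}\label{mix}
\int_{A_\fp}f(xu(y)a^m)\,dy\longrightarrow\int f\,dm_X\qquad(m\to+\infty),
\end{equation}
uniformly for $x$ in compact sets. Indeed, thickening $u(A_\fp)$ by a small lower triangular group does not change the left side, and turns it into a matrix coefficient. We also need the usual non-divergence estimate (cf.\ \cite{DS}).

\begin{lemma}\label{nondiv}
For each $\varepsilon>0$ there is a compact set $C\subset X$ with the following property. If $x$ is non-cuspidal, then in every sufficiently large ball about $0$ the proportion of $y$ with $xu(y)\notin C$ is at most $\varepsilon$.
\end{lemma}

\begin{proof}
We may assume that $\varepsilon<1$ lies in $|k_\fp^\times|$, and scale $g$ so that $|\det g|\le1$. Choose a $\Delta$-stable lattice $\Lambda\subset k^2$ of vectors whose entries have no pole away from $\fp$. By Mahler's criterion, the classes of those $h$ with $\|(gh)^{-1}\xi\|\ge\varepsilon$ for all $0\neq\xi\in\Lambda$ form a compact set $C$.

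Let $h$ represent $x$. On each rational line take a shortest non-zero $\xi\in\Lambda$, and write $(gh)^{-1}\xi=(\xi_1,\xi_2)$. Then $\xi_2\ne0$, and
\[
\|(ghu(y))^{-1}\xi\|=\max(|\xi_1-y\xi_2|,|\xi_2|).
\]
The set $B_\xi$ where this is $<1$ is empty or a ball. The subset where it is $<\varepsilon$ has relative measure at most $\varepsilon$. The $B_\xi$ are disjoint, since independent vectors of $\Lambda$ have determinant of absolute value $\ge1$. A large ball about $0$ is therefore contained in no $B_\xi$, so it contains every $B_\xi$ that it meets.
\end{proof}

Now let $X_1,\ldots,X_r$ be spaces of this kind, with Haar measures $m_i$, and let $S$ act diagonally on their product. Let $f_i:X_i\to\FF$ be functions invariant under an open subgroup of $S$, and put $f(x)=\sum_if_i(x_i)$.

\begin{lemma}\label{shear}
Let $\nu$ be an $S^+$-invariant probability measure on $\prod X_i$ which projects to $m_1$ on $X_1$, and to $m_1\times m_i$ on $X_1\times X_i$ for each $i>1$. If $f$ is constant on $\supp\nu$, then $f_1$ is constant.
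\end{lemma}

\begin{proof}
We use induction on $r$, the case $r=1$ being clear. The given projections are ergodic by mixing, so we may replace $\nu$ by an ergodic component. Let $c$ be the value of $f$ on $\supp\nu$. By the ergodic theorem and Egorov's theorem, there is a set $C\subset\supp\nu$ of positive measure with the following property. For each compact open $B$, the proportion of $y$ in a growing ball about $0$ with $xu(y)\in B$ tends to $\nu(B)$, uniformly in $x\in C$.

Choose a fibre over $X_2$ in which $C$ has positive conditional measure and $x_1$ has conditional law $m_1$. Orbits of $S^+$ are $m_1$-null. So in this fibre we find points $x^{(n)}$ and $x^{(n)}h^{(n)}$ of $C$ with
\[
h^{(n)}\to1\text{ in }S^r,\qquad h_2^{(n)}=1,\qquad h_1^{(n)}\notin S^+ .
\]
We have
\[
u(-y)\begin{pmatrix}\alpha&\beta'\\\gamma&\delta\end{pmatrix}u(y)=
\begin{pmatrix}\alpha-\gamma y&\beta'+(\alpha-\delta)y-\gamma y^2\\\gamma&\delta+\gamma y\end{pmatrix}.
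\]
For a matrix near $1$ and outside $S^+$, the upper right entry is non-constant. Let $Y_n$ be the first power of $\varpi^{-1}$ for which $|(\alpha-\delta)Y_n|\ge1$ or $|\gamma Y_n^2|\ge1$ in some component of $h^{(n)}$. Then $|Y_n|\to\infty$, and along a subsequence
\[
u(-Y_ns)\,h^{(n)}u(Y_ns)\longrightarrow u(Q(s)):=\big(u(Q_1(s)),\ldots,u(Q_r(s))\big)
\]
locally uniformly in $s\in k_\fp$. The $Q_i$ are polynomials without constant term, not all zero, and $Q_2=0$.

We claim that $f(xu(Q(s)))=c$ for all $x\in\supp\nu$ and all $s$. Suppose not. Then there are a compact open $B\ni x$ and a ball $D\ni s$ such that $f(x'u(-y)h^{(n)}u(y))\ne c$ for $x'\in B$, $y\in Y_nD$ and $n$ large. Since $x^{(n)}h^{(n)}u(y)\in\supp\nu$, it follows that $x^{(n)}u(y)\notin B$ for all $y\in Y_nD$. Let $D'\supset D$ be a ball about $0$. By ergodicity there is a ball $D''$ about $0$ such that $B'=Bu(D'')$ has measure greater than $1-\mathrm{vol}(D)/\mathrm{vol}(D')$. For large $n$ we have $Y_nD+D''=Y_nD$, so $x^{(n)}u(y)\notin B'$ for all $y\in Y_nD$. This contradicts the uniform convergence for $B'$ along the balls $Y_nD'$, and proves the claim.

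The $Q_i$ are not all equal, so $Q_1\ne Q_{i_0}$ for some $i_0>1$. By the claim and $S^+$-invariance,
\[
\sum_i\Big(f_i\big(x_iu(Q_i(s)-Q_{i_0}(s))\big)-f_i(x_i)\Big)=0\quad\text{on }\supp\nu .
\]
The term $i=i_0$ vanishes. By induction, $f_1(xu(y))-f_1(x)$ is independent of $x$ for an unbounded set of $y$. These $u(y)$ permute the level sets of $f_1$. By mixing each level set has measure $0$ or $1$, so $f_1$ is constant.
\end{proof}

\begin{lemma}\label{indep}
Suppose that $X_1$ has only finitely many cusps in common with each $X_i$, $i>1$. Suppose also that $\sum_if_i(ha^m)=0$ for all $h$ in a non-empty open set $H\subset S$ and all $m\ge m_0$. Then $f_1$ is constant.
\end{lemma}

\begin{proof}
Let $\iota=\mat{0}{1}{-1}{0}$. Cusps are dense, so we can choose $h\in H$ such that $h\iota\infty$ is a cusp of $X_1$ and of no other $X_i$. Let $x\in\prod X_i$ be the class of $h\iota$. We use the identity
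\[
u(\vartheta^nz)\,a^{n+m}=\iota\,u(-\vartheta^{-n}z^{-1})\,a^m\mat{z^{-1}}{0}{\vartheta^{n+2m}}{z}.
\]
It shows that there is a small ball $D$ about $-1$ such that, for all large $n$,
\[
f(xu(y)a^m)=0\qquad(y\in\vartheta^{-n}D,\ m\ge0).
\]
Let $\nu_0$ be a limit point of the uniform measures on $xu(\vartheta^{-n}D)$. The set $\vartheta^{-n}D$ is a fixed proportion of a ball about $0$, so $\nu_0$ is a probability measure by Lemma \ref{nondiv}. It is $S^+$-invariant, and its projection to $X_1$ is the invariant measure on the compact orbit $x_1S^+$.

For $i>1$ its projection to $X_i$ is $m_i$. To see this, fix $M$ and cut $x_iu(\vartheta^{-n}D)$ into pieces $x_iu(y)a^{-M}u(A_\fp)a^M$. Apply Lemma \ref{nondiv} to $x_ia^{-M}$. For large $n$, all but a proportion $O(\varepsilon)$ of the base points $x_iu(y)a^{-M}$ lie in a compact set independent of $M$. Now use (\ref{mix}), letting $M\to\infty$ and then $\varepsilon\to0$.

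The stabilizer of $x_1$ in $S^+$ is unbounded. It acts trivially on $x_1S^+$ and, by mixing, ergodically on $X_i$. So the projection of $\nu_0$ to $X_1\times X_i$ is a product measure. By (\ref{mix}), any limit point $\nu$ of the translates of $\nu_0$ by $a^m$, $m\to+\infty$, has the projections required in Lemma \ref{shear}. Finally, $f=0$ on $\supp\nu$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nonzero}]
Choose representatives $\sigma\in\TT(\Ad_f)$ for $G_0/G_1$, including $1$, and put $R(g)=\sum_\sigma\bar\chi_0(\sigma)F_v(\sigma g)$. Suppose that $\mu_v=0$. Then $R(tg_0d^m)=0$ for all $t\in\TT(\Ad_f)$ and all large multiples $m$ of $b$.

Any $h\in S$ near $1$ is a product $\tau(x)h'$, with $h'$ lower triangular and near $1$. Then $d^{-m}h'd^m\in I$. As $a=d^{2b}$ modulo the centre, we obtain $R(tg_0ha^m)=0$ for all such $h$ and all large $m$.

Fix $t$. The function $h\mapsto F_v(\sigma tg_0h)$ is defined on a space $X_\sigma$ as above, with cusps $(\sigma tg_0)_\fp^{-1}\PP^1(k)$. If $X_\sigma$ and $X_1$ share three cusps, then $\sigma_\fp\in\mathrm{PGL}_2(k)\cap\TT(k_\fp)=\TT(k)$, and $\sigma=1$ by Lemma \ref{geom}. So Lemma \ref{indep} shows that $F_v$ is constant on $tg_0S$. This holds for each $t$, hence $v=0$ by Lemma \ref{nonconst}. This is a contradiction.
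\end{proof}

\section{Zeros of $L$-functions}\label{SL}

We recall the sign of $L(E/K,\chi,s)$ for an id\`ele class character $\chi$ trivial on $\Ad^\times$ (see \cite{Tunnell}). It is a product of local signs. The local sign is $+1$ at places which split in $K$ and at places of good reduction. It is $-1$ at a place which does not split in $K$, where $E$ has split multiplicative reduction and $\chi$ is trivial. In particular, if $\fp\nmid\fn$, then $r(\chi)$ is odd for every character of $G$.

\begin{lemma}\label{GZ}
If $\chi$ is not exceptional, then $r(\chi)=1$. The converse holds if $\fp\nmid\fn$.
\end{lemma}

\begin{proof}
Up to a non-zero scalar, $P_\chi$ is the value at $g_0d^n\varphi$ of a $\TT(\Ad_f)$-equivariant linear map $\mathcal P_\chi$ on the finite part of the representation of $E$. Qiu's formula \cite[Theorem 1.2.1]{Qiu}, valid in every characteristic, states that
\[
\langle\mathcal P_\chi(\phi),\mathcal P_{\chi^{-1}}(\phi')\rangle_{\mathrm{NT}}=C\,L'(E/K,\chi,1)\,\alpha(\phi,\phi').
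\]
Here $C\ne0$, and $\alpha$ is a product of local toric integrals. The form $\alpha$ is non-zero if $\infty$ is the only place with local sign $-1$ \cite[\S1.3]{Qiu}. If $P_\chi\ne0$, positivity of the height gives $r(\chi)\le1$. Tate's inequality \cite{Tate} says that $r(\chi)$ is at least the dimension of the eigenspace containing $P_\chi$. So $r(\chi)=1$.

Conversely, let $\fp\nmid\fn$ and $r(\chi)=1$. Then $\mathcal P_\chi$ is non-zero on some pure tensor. We replace its local components, one at a time, by those of $g_0d^n\varphi$. For this we must check that the latter are test vectors (cf.\ \cite{GP}).

At $v\mid\fn$ the torus is split and $\chi$ is unramified. An equivariant functional is a multiple of the zeta integral, which sends the newvector to a non-zero local $L$-value.

At $v\nmid\fn$ a functional is determined by its values on the translates of the spherical vector, which are indexed by the lattices in $K\otimes k_v$. The torus acts transitively on the lattices of a given conductor exponent $m$. Let $m_0$ be the conductor exponent of $\chi_v$. For $m<m_0$ the values vanish by equivariance. For $m\ge m_0$, the Hecke relation expresses the values at $m+1$ through those at exponents $\le m$. So a non-zero functional is non-zero at exponent $m_0$, which is that of our vector.
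\end{proof}

Degrees are taken over $\FF_q$, and we put $N=n\deg\fp$. Call an ideal of $\OO_K$ \emph{primitive} if it is a product of split primes not dividing $\fp$, no two of which are conjugate.

\begin{lemma}\label{sep}
Distinct primitive ideals $\fa,\fb$ with the same class in $G_n$ satisfy $\deg\fa+\deg\fb\ge2N$. Each class of $G_n$ contains $O(1+q^{l-N})$ primitive ideals of degree $l$.
\end{lemma}

\begin{proof}
We have $\fa\bar\fb=\alpha\fc\OO_K$, with $\fc$ a fractional ideal of $A$ and $\alpha\fc\subset\OO_n$. As $\fa\ne\fb$, we have $\alpha\notin k$. Then $0\ne(\alpha-\bar\alpha)\fc\subset\fp^n\OO_K$, while $|\alpha-\bar\alpha|\le|\alpha|$ at the unique place above $\infty$. This gives the inequality. So primitive ideals of degree $l$ have distinct classes in $G_{n'}$ once $n'\deg\fp>l$, and the count follows.
\end{proof}

The next result uses the explicit formula, in the manner of \cite{Brumer,HB}.

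\begin{proposition}\label{analytic}
\begin{enumerate}
\item For characters $\chi$ of $G_n$ we have $r(\chi)=O(n)$. For each fixed $i\ge1$ we have $\sum_\chi r(\chi)^{2i}=O(h_n)$.
\item Suppose that $\fp\nmid\fn$. Let $H\subset G$ be a closed, topologically finitely generated subgroup. Then every character of $H$ of finite order has infinitely many non-exceptional extensions to $G$.
\end{enumerate}
\end{proposition}

\begin{proof}
By the theorems of Grothendieck and Deligne, $L(E/K,\chi,s)=\prod_z(1-zq^{1-s})$ with $|z|=1$. The conductor formula bounds the number of factors by $4N+O(1)$, so $r(\chi)=O(n)$. The Euler product gives
\[
\sum_zz^l=-q^{-l/2}\sum_{m\deg\fq=l}\deg\fq\cdot t(\fq,m)\chi(\fq)^m+O(q^{-l/2}).
\]
Here $\fq$ runs through the primes of $K$ unramified over $k$ and prime to $\fp\fn$, and $t(\fq,m)\in[-2,2]$ is the normalized trace of the $m$th power of Frobenius. The terms with $m\ge3$, and those with $\fq$ inert and $m=2$, have bounded sum over all $l$.

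If $\fq$ is inert and lies over $v$, then $\chi(\fq)=1$ and $t(\fq,1)=s_v-1$, where $s_v$ is the normalized trace on the symmetric square. Let $\eta$ be the quadratic character of $K/k$. For even $l$ these primes contribute
\[
q^{-l/2}\,\frac l2\sum_{\deg v=l/2}(1-\eta(v))(1-s_v).
\]
The symmetric square is geometrically irreducible, as $E$ is non-isotrivial. By Deligne's bound the contribution is therefore $1+O(q^{-l/4})$, with $1$ replaced by $1-(-1)^{l/2}$ if $K/k$ is a constant extension.

The Fej\'er kernel $\sum_{|l|\le M}(1-|l|/M)z^l$ is non-negative on the circle and equals $M$ at $z=1$. Summing it over the $z$, we obtain
\begin{equation}\label{explicit}
r(\chi)\le\frac{4N}M+\frac12+O\Big(\frac1M\Big)+\frac2M\operatorname{Re}\sum_{m=1,2}\ \sum_{\substack{\fq\text{ split}\\ m\deg\fq\le M}}c(\fq,m)\chi(\fq)^m .
\end{equation}
The coefficients do not depend on $\chi$, and $|c(\fq,m)|\le2\deg\fq\cdot q^{-m\deg\fq/2}$.

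For (1), take $M=\lfloor N/2i\rfloor$. The terms with $m=2$ contribute $O(1)$. Expand the $2i$th absolute moment of the sum with $m=1$. By Lemma \ref{sep}, a product of $2i$ of the primes is trivial in $G_n$ only if they fall into conjugate pairs. So the mean is $O\big((\sum|c(\fq,1)|^2)^i\big)=O(M^{2i})$, as required.

For (2), take $M=\lfloor1.8N\rfloor$, and average (\ref{explicit}) over the extensions which factor through $G_n$. Their number tends to infinity. Only those $\fq^m$ survive whose class lies in the image $H_n$ of $H$. If $H$ has $\rho$ generators, then $|H_n|=O(n^\rho)$ by Proposition \ref{tower}. Let $l_0=(2\rho+4)\log_qn$. By Lemma \ref{sep}, the surviving $\fq^m$ of degree greater than $l_0$ contribute
\[
\ll\sum_{l_0<l\le M}l\,n^\rho(1+q^{l-N})q^{-l/2}=O(1)
\]
to the double sum. Suppose that the other survivors involve $\rho+1$ distinct, pairwise non-conjugate primes. Products of their squares then give $\gg(n/\log n)^{\rho+1}$ primitive ideals of degree less than $N$. These have distinct classes in $H_n$, which is impossible for large $n$. So the other survivors also contribute $O(1)$.

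The mean of $r(\chi)$ is thus at most $4/1.8+1/2+o(1)<2.8$. Since $r(\chi)$ is odd, a positive proportion of the extensions have $r(\chi)=1$. Now apply Lemma \ref{GZ}.
\end{proof}

\section{Proof of Theorem \ref{T1}}

Fix a character $\chi_0$ of $G_0$, and let $w$, $j$ and $\mathcal V$ be as in \S\ref{Sord}. By Proposition \ref{nonzero} and Lemma \ref{line}, for each $v\in\mathcal V$ there is a slow surjection $\psi_v:\Gamma\to\ZZ_p$ under which $\mu_v$ has non-zero image in $\FF[[\ZZ_p]]=\FF[[X-1]]$. Let $\lambda_v$ be the order of this image at $X=1$.

Let $n$ be large, and let $\chi$ have conductor $\fp^n$ and restriction $\chi_0$ to $G_0$. The map $x\mapsto1+x\omega$ identifies the groups $\fp^{n-j}/\fp^n$ and $\TT_{n-j}/\TT_n$. So there is $c\in A_\fp^\times$, unique modulo $\fp^j$, with
\[
\chi(1+x\omega)=\theta(-cx\varpi^{-n})\qquad(x\in\fp^{n-j}).
\]
By (\ref{tau}), $d^{-n}\tau(x)d^n$ is the product of $u(x\varpi^{-n})$ and a lower triangular matrix which fixes $w$. Hence
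\[
\sum_{x\in\fp^{n-j}/\fp^n}\chi(1+x\omega)\,\tau(x)d^nw=d^nw_{c,j}.
\]
Combine this with (\ref{ell}) and the definition of $w$. For every character $\chi'$ of $G_{n-j}$ trivial on $G_0$ we get
\begin{equation}\label{twist}
\ell(P_{\chi\chi'})=C\sum_{t\in G_{n-j}/G_1}\chi'(t)\Phi(t),
\qquad\Phi(t)=\chi(t)F_{w_{c,j}}(tg_0d^n),
\end{equation}
with $C\ne0$. The values of $\Phi$ lie in $\bar\ZZ_p$. Since $\Gamma$ is pro-$p$, the reduction of $\chi$ is $\bar\chi_0$. By (\ref{measure}), the reduction of $\Phi$, summed over the cosets of $G_0$, is the measure $\mu_v$ at level $n-j$, where $v=U^{n-j}d^j\bar w_{c,j}\in\mathcal V$.

As $\psi_v$ is slow and $\mathcal V$ is finite, we can choose $p^s\gg n$ such that the characters $\chi'=\zeta^{\psi_v}$ with $\zeta^{p^s}=1$ factor through $G_{n-j}$. For these characters, the sum in (\ref{twist}) is the value at $\zeta$ of a polynomial over $\bar\ZZ_p$. The reduction of this polynomial agrees with the image of $\mu_v$ modulo $(X-1)^{p^s}$. For large $n$ it therefore has order exactly $\lambda_v$ at $X=1$. So the polynomial has at most $\lambda_v$ roots reducing to $1$, and at most $\lambda_v$ of the $p^s$ characters $\chi\chi'$ are exceptional.

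These cosets partition the characters of conductor $\fp^n$ with given $\chi_0$ and $c\bmod\fp^j$. Hence $O(h_n/n)$ characters of conductor $\fp^n$ are exceptional. Since $h_n$ grows geometrically, $\EE(n)=O(h_n/n)$.

The assertion on $r(\chi)$ follows from Lemma \ref{GZ}. By Tate's inequality,
\begin{equation}\label{rank}
h_n-\EE(n)\le\rank E(K_n)\le\sum_\chi r(\chi)\le h_n+\sum_{\chi\text{ exceptional}}r(\chi).
\end{equation}
By H\"older's inequality and Proposition \ref{analytic}(1), the last sum is $O(h_n\,n^{-1+1/(2i)})$ for every $i$. \qed

\section{Proof of Theorem \ref{T2}}

We first count zeros of power series. Let $\Gamma=\ZZ_p^\infty$ have a decreasing basis of open subgroups $\Gamma_n$, with respect to which its coordinates are slow. Characters are of finite order. The \emph{density} of a set of characters means its proportion among the characters of $\Gamma/\Gamma_n$. In this section $\fo$ is the ring of integers of any finite extension $\mathcal K/\QQ_p$, with residue field $\FF$, and $\val$ is the valuation on $\bar\QQ_p$ normalized on $\mathcal K$.

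Put $R=\FF[[\Gamma]]$. Let $\Sigma\subset\ZZ_p^\times$ be the image of the cyclotomic character of $\mathcal K$. It is open, and acts on $R$ by the power maps of $\Gamma$. For $0<c\le1$, let $I(\chi,c)$ be the set of elements of $R$ whose lifts $\tilde f\in\fo[[\Gamma]]$ satisfy $\val\chi(\tilde f)\ge c$. This is a closed ideal. It is $\Sigma$-stable, because Galois conjugation preserves $\val$.

\begin{lemma}\label{ideal}
Write $\Gamma=\ZZ_p^a\times\Gamma'$ using the first $a\ge1$ coordinates, and put $R'=\FF[[\Gamma']]$. Let $J\subset R$ be a closed $\Sigma$-stable ideal such that $M=R/J$ is generated by $\lambda<\infty$ elements over $R'$.
\begin{enumerate}
\item For each $c$, the characters $\chi$ with $J\subset I(\chi,c)$ have density $O(n^{-a})$.
\item There are $0\ne g\in R'$ and $\gamma_1,\ldots,\gamma_\lambda\in\Gamma\smallsetminus\{1\}$ with $g\prod(\gamma_i-1)\in J$.
\end{enumerate}
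\end{lemma}

\begin{proof}
(1) Modulo $J$, each basis element $\gamma$ of $\ZZ_p^a$ satisfies a monic polynomial of degree $\lambda$ over $R'$. So $\val(\chi(\gamma)-z)\ge c/\lambda$ for one of $\lambda$ numbers $z$ which depend only on $\chi|_{\Gamma'}$. The number of such roots of unity $\chi(\gamma)$ is bounded in terms of $c$ and $\lambda$. On the other hand, by slowness, $\gg n^a$ characters of $\Gamma/\Gamma_n$ are trivial on $\Gamma'$.

(2) A subscript $l>a$ will denote the quotient obtained by discarding the coordinates beyond the $l$th. Write $M$ as a quotient of $R'^\lambda$. Its rank over the domain $R'$ is at least $\rho$ if and only if all minors of size $\lambda-\rho+1$ formed from relations vanish. This holds if and only if $\rank M_l\ge\rho$ for all $l$. The same applies to the quotients $M/\delta M$ with $\delta\in R$. Put $\rho=\rank M$.

We use Chai's rigidity theorem \cite{Chai}: a reduced irreducible closed formal subscheme of a formal torus over $\bar\FF$, stable under an open subgroup of $\ZZ_p^\times$, is a formal subtorus. The group $\Sigma$ permutes the finitely many minimal primes over $J_l$ in $\bar\FF[[\ZZ_p^l]]$. So each of them is the kernel of the map to $\bar\FF[[\ZZ_p^l/H]]$, for some saturated subgroup $H$.

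Let $\gamma$ be the first basis element of $\Gamma$, and fix $p^s\ge\lambda$. If a minimal prime as above meets $\bar\FF[[\Gamma'_l]]$ trivially, then $\Gamma'_l$ embeds in $\ZZ_p^l/H$ with index at most $\lambda$. This prime then contains $\gamma^{p^s}\gamma'-1$ for some $\gamma'\in\Gamma'$. The generic fibre of $M_l$ is an algebra of dimension at most $\lambda$, so it is killed by an element of the form
\[
\delta=\prod_{i=1}^\lambda(\gamma^{p^s}\gamma_i'-1),\qquad\gamma_i'\in\Gamma' .
\]
Thus, for each $l$, the set of $(\gamma'_i)\in\Gamma'^\lambda$ with $\rank(M/\delta M)_l\ge\rho$ is non-empty. These sets are closed and decrease with $l$, so they have a common point. For this point $\rank M/\delta M=\rank M$, so $\delta M$ is a torsion $R'$-module. Hence $g\delta\in J$ for some non-zero $g\in R'$.
\end{proof}

\begin{proposition}\label{MM}
Let $Z$ be the set of characters which vanish on a given subset of $\fo[[\Gamma]]$. Suppose that every character of every closed, topologically finitely generated subgroup of $\Gamma$ has an extension outside $Z$. Then $Z$ has density $O(n^{-B})$ for every integer $B\ge0$.
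\end{proposition}

\begin{proof}
By a \emph{hyperplane} we mean a set $\{\chi\mid\chi(\gamma)=\zeta\}$, where $\gamma\in\Gamma$ is not a $p$th power. We first show that, outside finitely many hyperplanes, $Z$ has density $O(n^{-B})$.

The given subset contains some $f\neq0$. Scale it so that $\bar f\ne0$, and let $J$ be the closed $\Sigma$-stable ideal generated by $\bar f$. Then $J\subset I(\chi,1)$ for $\chi\in Z$. By Lemma \ref{line} and the topological Nakayama lemma, we may assume that $J$ satisfies the hypothesis of Lemma \ref{ideal} with $a=1$.

Suppose in general that $J$ satisfies it for $a$, and take $g$ and $\gamma_i$ from part (2). If $J\subset I(\chi,c)$, then either $g\in I(\chi,c/2)$ or $\val(\chi(\gamma_i)-1)>c/(2\lambda)$ for some $i$. In the second case $\chi$ lies in one of finitely many hyperplanes. In the first case $I(\chi,c/2)$ contains the closed $\Sigma$-stable ideal generated by $J$ and $g$. By Lemma \ref{line} for $g\in R'$, this ideal satisfies the hypothesis with $a+1$, after a change of coordinates. Continue until $a\ge B$, and apply part (1).

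We now argue by induction on $B$, the case $B=0$ being trivial. A non-empty hyperplane is a translate $\chi_1\widehat{\Gamma''}$ of the character group of $\Gamma''=\Gamma/\gamma^{\ZZ_p}$. Some coordinate $\psi$ is a unit at $\gamma$, so the hyperplane has density $O(1/n)$. Subtracting multiples of $\psi$ from the other coordinates gives slow coordinates on $\Gamma''$. After twisting by $\chi_1$ and enlarging $\fo$, the intersection of $Z$ with the hyperplane satisfies the hypotheses for $\Gamma''$. By induction its relative density is $O(n^{-B+1})$.
\end{proof}

Now suppose that $E$ has good ordinary reduction at $\fp$, and let $\alpha\in\ZZ_p^\times$ be the unit root of $X^2-a_\fp X+|\fp|$. For large $n$ the Hecke relation gives $\mathrm{Tr}_{K_{n+1}/K_n}P_{n+1}=a_\fp P_n-P_{n-1}$. So the points
\[
z_n=\alpha^{-n}(P_n-\alpha^{-1}P_{n-1})\in E(K_n)\otimes\ZZ_p
\]
are compatible under the trace. Put $\mathcal M=\bigcup_nE(K_n)$. Each homomorphism $\ell':\mathcal M\to\ZZ$ defines
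\[
f_{\ell'}=\lim_n\sum_{\sigma\in G_n}\ell'(z_n^\sigma)\,\sigma\ \in\ZZ_p[[G]].
\]
If $\chi$ has large conductor $\fp^n$, then $\chi(f_{\ell'})=\alpha^{-n}\ell'(P_\chi)$.

The group $\mathcal M\subset\hat K^\times/q_E^\ZZ$ has finite torsion, say of order $m$. If $Q\in\mathcal M$ has a positive multiple in $E(K_n)$, then its conjugates over $K_n$ differ from it by torsion, so $mQ\in E(K_n)$. Modulo torsion, $\mathcal M$ is therefore an increasing union of saturated finitely generated subgroups, and hence is free. So the $\ell'$ separate the points of $\mathcal M\otimes\CC$.

It follows that the common zeros of the $f_{\ell'}$ are the exceptional characters, up to a finite set. Fix their restriction to $G_0$. Then Proposition \ref{analytic}(2), applied to subgroups containing $G_0$, verifies the hypothesis of Proposition \ref{MM}. Hence $\EE(n)=O(h_nn^{-B})$ for every $B$. The rank formula follows from (\ref{rank}) and $r(\chi)=O(n)$. \qed

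\section{Proof of Theorem \ref{T3}}

We construct a tower of two quadratic extensions along which the sign changes twice. Let $k^{(0)}=\FF_q(t)$ and
\[
E:\ y^2=x(x-1)(x-2t+1).
\]
The places of bad reduction are $t=1$, $t=1/2$ and the pole of $t$. At $t=1$ the reduction is split multiplicative. Choose a monic quadratic $D\in\FF_q[t]$ such that $D(1)$ is a non-square and $D(1/2)=1$. Choose $c\in\FF_q$ with $c/2$ a non-square, and define $k^{(1)}=\FF_q(u)$ and $k^{(2)}=k=\FF_q(T)$ by
\[
t=u^2,\qquad u=\frac{T^2}{T^2-c}.
\]
Put $K^{(i)}=k^{(i)}(\sqrt D)$ and $K=K^{(2)}$.

All places above $t=1/2$ or above the pole of $t$ split in $K^{(i)}/k^{(i)}$. The places above $t=1$ behave as follows.
\begin{itemize}
\item In $k^{(0)}$ there is one, and it is inert in $K^{(0)}$.
\item In $k^{(1)}$ there are two, $u=\pm1$, and both are inert in $K^{(1)}$.
\item In $k$ there are two. The pole $\infty$ of $T$ is inert in $K$. The place $T^2=c/2$ has degree $2$, so it splits in $K$.
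\end{itemize}
The prime $\fp=(T)$ is the only place above $t=0$. Its ramification index is $4$, and $E$ has good reduction there. So $E/k$, $K$ and $\fp$ satisfy our hypotheses.

Let $G'$ and $G'_m$ be the groups attached to $K^{(0)}/k^{(0)}$, with $t=1$ as the infinite place and $t=0$ as the prime. There are $\gg q^m$ characters $\chi^{(0)}$ of $G'_m$ trivial on the torsion of $G'$. Let $\chi^{(i)}$ be the composite of $\chi^{(0)}$ with the norm from $K^{(i)}$. Then $\chi=\chi^{(2)}$ is a character of $G_{4m}$ trivial on $G_0$. By class field theory, each $\chi$ arises at most four times.

Let $r_i$ be the order of $L(E/K^{(i)},\chi^{(i)},s)$ at $s=1$. The quotient of two consecutive $L$-functions is again a twisted $L$-function of $E$, hence a polynomial in $q^{-s}$. So $r_0\le r_1\le r_2$. By the rule recalled in \S\ref{SL}, the three signs are $-1$, $+1$ and $-1$. Therefore $r(\chi)=r_2\ge3$, and $\chi$ is exceptional by Lemma \ref{GZ}. Taking $m=\lfloor n/4\rfloor$ gives $\gg q^{n/4}\gg h_n^{1/4}$ such characters. \qed

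\medskip
\noindent{\bf Remark.} The reduction of this curve at $\fp$ is $y^2=x^3-x$. It is ordinary if $p\equiv1\bmod4$ and supersingular if $p\equiv3\bmod4$. So finiteness of the exceptional set fails at primes of both kinds.

\begin{thebibliography}{99}
\bibitem{BD} M.~Bertolini, H.~Darmon, Heegner points, $p$-adic $L$-functions, and the Cerednik--Drinfeld uniformization, Invent. Math. 131 (1998).
\bibitem{Br04} F.~Breuer, Higher Heegner points on elliptic curves over function fields, J. Number Theory 104 (2004); arXiv:math/0304216.
\bibitem{Br07} F.~Breuer, CM points on products of Drinfeld modular curves, Trans. Amer. Math. Soc. 359 (2007).
\bibitem{BI} F.~Breuer, B.-H.~Im, Heegner points and the rank of elliptic curves over large extensions of global fields, Canad. J. Math. 60 (2008).
\bibitem{Brumer} A.~Brumer, The average rank of elliptic curves I, Invent. Math. 109 (1992).
\bibitem{Chai} C.-L.~Chai, A rigidity result for $p$-divisible formal groups, Asian J. Math. 12 (2008).
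\bibitem{CIK} S.~Choi, B.-H.~Im, B.~Kim, Analytic rank-one elliptic curves over function fields and their rank over certain ring class fields, arXiv:2603.29686.
\bibitem{Cornut} C.~Cornut, Mazur's conjecture on higher Heegner points, Invent. Math. 148 (2002).
\bibitem{CV} C.~Cornut, V.~Vatsal, Nontriviality of Rankin--Selberg $L$-functions and CM points, in: $L$-functions and Galois representations, Cambridge Univ. Press, 2007.
\bibitem{DS} S.~G.~Dani, J.~Smillie, Uniform distribution of horocycle orbits for Fuchsian groups, Duke Math. J. 51 (1984).
\bibitem{Drinfeld} V.~G.~Drinfeld, Elliptic modules, Math. USSR Sbornik 23 (1974).
\bibitem{GR} E.-U.~Gekeler, M.~Reversat, Jacobians of Drinfeld modular curves, J. Reine Angew. Math. 476 (1996).
\bibitem{GP} B.~Gross, D.~Prasad, Test vectors for linear forms, Math. Ann. 291 (1991).
\bibitem{HB} D.~R.~Heath-Brown, The average analytic rank of elliptic curves, Duke Math. J. 122 (2004).
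\bibitem{HM} R.~Howe, C.~Moore, Asymptotic properties of unitary representations, J. Funct. Anal. 32 (1979).
\bibitem{Longhi} I.~Longhi, Non-Archimedean integration and elliptic curves over function fields, J. Number Theory 94 (2002).
\bibitem{Mazur} B.~Mazur, Modular curves and arithmetic, Proc. ICM Warsaw, 1983.
\bibitem{Monsky} P.~Monsky, On $p$-adic power series, Math. Ann. 255 (1981).
\bibitem{Qiu} C.~Qiu, The Gross--Zagier--Zhang formula over function fields, Math. Ann. 384 (2022); arXiv:1903.02092.
\bibitem{Ratner} M.~Ratner, Horocycle flows, joinings and rigidity of products, Ann. of Math. 118 (1983).
\bibitem{TTT} K.-S.~Tan, F.~Trihan, K.-W.~Tsoi, Iwasawa Main Conjecture for ordinary semistable elliptic curves over global function fields, arXiv:2603.11615.
\bibitem{Tate} J.~Tate, On the conjectures of Birch and Swinnerton-Dyer and a geometric analog, S\'em. Bourbaki 306 (1966).
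\bibitem{Tunnell} J.~Tunnell, Local $\epsilon$-factors and characters of $\mathrm{GL}(2)$, Amer. J. Math. 105 (1983).
\bibitem{Vatsal} V.~Vatsal, Uniform distribution of Heegner points, Invent. Math. 148 (2002).
\bibitem{Vigni} S.~Vigni, On ring class eigenspaces of Mordell--Weil groups of elliptic curves over global function fields, J. Number Theory 128 (2008).
\end{thebibliography}
\end{document}
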